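\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\DISJ}{\mathrm{DISJ}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Average-Case Multiparty Communication Complexity\\ of Disjointness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the average-case complexity of $k$-party Disjointness in the
`Number on the Forehead' model for every constant $k$. Let the input bits be
independent, with the bias that makes the two answers equally likely. Then every
protocol with constant advantage needs $\Omega(n^{1/k}/k)$ bits, however the players
interact, and $O(n^{1/k})$ bits suffice. For three players we show that no product
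distribution is harder by more than a factor of $\log n$. This gives a three-party
analogue of the theorem of Babai, Frankl and Simon.

On the same inputs, $O(n^{1/(2k)}\log n)$ qubits suffice. Our lower bound is therefore
out of reach of the discrepancy method and its generalization, both of which apply
to quantum protocols. We use instead an inequality that limits how much one
communicated bit can reduce the grid norm of a non-negative function. It also yields a
strong direct product theorem and a trade-off among the players.

We do not improve Sherstov's $\Omega(\sqrt n)$ bound on the worst-case complexity.
\end{abstract}

\section{Introduction}

In the `Number on the Forehead' model of Chandra, Furst and Lipton \cite{CFL83}, each of
$k$ players sees all parts of the input but one. Lower bounds in this model carry over to
circuits, branching programs and propositional proofs. A central test case is
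Disjointness, which asks whether $k$ subsets of $[n]$ have an empty intersection.

For two players, Disjointness is understood both in the worst case and on independent
inputs. Its randomized complexity is $\Theta(n)$ \cite{KS92,Raz92}. Babai, Frankl and
Simon \cite{BFS86} showed that the hardest product distribution requires $\sqrt n$ bits
up to a logarithmic factor, which was later removed \cite{BGK15,HMST26}.

For three or more players, we know of no earlier tight answer to either question.
Chattopadhyay and Ada \cite{CA08} and Lee and Shraibman \cite{LS09} proved the first
polynomial bound for unrestricted protocols, $\Omega(n^{1/(k+1)})$ for constant $k$.
Sherstov \cite{She14} raised it to $\Omega(\sqrt n/(2^kk))$. The hard distributions in
these proofs are built from dual polynomials and correlate the players' sets. For
independent sets, Beame, Pitassi, Segerlind and Wigderson \cite{BPSW06} proved a bound of
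$\Omega(n^{1/3})$ for three players, provided that one of them speaks only once, at the
start. The exponent $1/k$ also appears in their discussion of the limits of corruption
arguments under product distributions.

The obstacle is one of method. The bounds of \cite{CA08,LS09,She14} rest on a
generalization of the discrepancy method of Babai, Nisan and Szegedy \cite{BNS92}, and
such bounds hold for quantum protocols too \cite{LSS09}. On independent bits, quantum
protocols for Disjointness are almost quadratically cheaper than the best known classical
ones. A tight bound must therefore use some classical feature of protocols. Wang, Wu and
Yang \cite{WWY26}, building on Kelley, Lovett and Meka \cite{KLM24}, recently found such
an argument for a different problem. They decompose a single cylinder intersection into
regular pieces. Their argument is for three players and incurs polynomial losses.

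In this work we avoid the analysis of a single cylinder intersection altogether. We walk
down the protocol tree one bit at a time and track a grid norm. The resulting method
works for any number of players and loses no factor of $2^k$.

\subsection{Our Main Result}

Let $\mu$ be the distribution in which each of the $k$ sets contains each element of $[n]$
independently with probability $p$, where $(1-p^k)^n=1/2$. Thus $p=\Theta(n^{-1/k})$, and
the sets are disjoint with probability exactly $1/2$. For a distribution $\lambda$, let
$D^{\epsilon}_{k,\lambda}(f)$ be the least cost of a deterministic $k$-party protocol that
agrees with $f$ with probability at least $1/2+\epsilon$ under $\lambda$.

\begin{theorem}\label{thm:intro-main}
For all $n\ge1$, $k\ge2$ and $0<\epsilon\le 1/2$,
\[ D^{\epsilon}_{k,\mu}(\DISJ_k)\ \ge\ \frac{\epsilon^2\,n^{1/k}}{2k}. \]
For every constant $\epsilon<1/2$ we have $D^{\epsilon}_{k,\mu}(\DISJ_k)=O(n^{1/k})$, where
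the hidden constant does not depend on $k$.
\end{theorem}

The complexity is thus $\Theta(n^{1/k})$ for constant $k$. It is polylogarithmic when
$k=\Omega(\log n/\log\log n)$ and superpolylogarithmic when $k=o(\log n/\log\log n)$.
For three players we also locate the maximum over all product distributions, including
those in which the elements of one set are arbitrarily correlated.

\begin{theorem}\label{thm:intro-three}
For every constant $0<\epsilon<1/2$,
\[ \Omega(n^{1/3})\ \le\ \max_{\lambda=\lambda_1\times\lambda_2\times\lambda_3}
D^{\epsilon}_{3,\lambda}(\DISJ_3)\ \le\ O(n^{1/3}\log n). \]
\end{theorem}

Two further consequences follow from the same argument. Solving $T$ independent instances
needs $\Omega(Tn^{1/k}/k)$ bits, even with success probability $2^{-T/10}$
(Corollary~\ref{cor:product}). If the players of a bounded-error protocol write at most
$c_1,\ldots,c_k\ge1$ bits respectively, then $c_1c_2\cdots c_k=\Omega(n)$ for constant $k$
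(Corollary~\ref{cor:tradeoff}).

These results do not settle the worst-case randomized complexity of Disjointness. For
constant $k\ge3$ it remains between $\Omega(\sqrt n)$ and $O(n)$.

\subsection{Proof Overview}

Draw $L$ independent sets for each forehead. They form a \emph{grid} of $L^k$ inputs. The
grid norm $\|W\|$ of a non-negative function $W$ is the $L^k$-th root of the expected
product of $W$ over the grid. It is at least the mean of $W$. The proof has three
ingredients.

The first is the Splitting Lemma. A player has only $L^{k-1}$ views of the $L^k$ inputs of
a grid. We show that making his next bit the same on all of them costs at most a factor of
$2^{-L^{k-1}}$, for one of the two values of the bit. The important point is that this
remains true after grids have been reweighted by an arbitrary $W$. The lemma can then be
applied again to the next bit. A protocol of cost $c$ therefore has a leaf on which $W$
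keeps a $2^{-c/L}$ fraction of its norm.

The second is an estimate for Disjointness. If $L$ is small compared to $n^{1/k}/k$, the
$L^k$ inputs of a grid are all disjoint with probability about $2^{-L^k}$, as if they were
independent.

The third is the choice of $W$. We give weight $2$ to disjoint inputs that the protocol
accepts, weight $0$ to intersecting inputs that it accepts, and weight $1$ to inputs that
it rejects. The mean of $W$ is then at least $1+\epsilon$, while its norm on any one leaf
is barely more than $1$. This forces $c=\Omega(\epsilon L)$.

Several of these ideas have a history. Grids of inputs are a standard tool against
simultaneous and one-way protocols \cite{BGKL03,BPSW06,VW09}, and grid norms were used in
\cite{KLM24,WWY26}. Lemma~\ref{lem:chess} is a weighted form of the convexity argument of
Erd\H{o}s \cite{Erd64}. It is a simple chessboard estimate in the sense of reflection
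positivity \cite{FILS78,CL17}. The step that we believe to be new is to apply it at every
node of a protocol, with weights that record the transcript and the protocol's errors.

\section{Preliminaries}

\subsection{Multiparty Communication Model}

An input is a tuple $x=(x_1,\ldots,x_k)$ in a finite set $Y=Y_1\times\cdots\times Y_k$,
and player $j$ sees every coordinate except $x_j$. A deterministic protocol is a binary
tree. Each internal node names a player $j$ and a function $\phi:Y\to\{0,1\}$ that does not
depend on $x_j$. We call such a function a \emph{cylinder in the $j$th dimension}. The
player writes $\phi(x)$ on the blackboard, and the protocol moves to the corresponding
child. Each leaf carries an output, and the cost is the depth of the tree.

We identify a node with the set of inputs that reach it. For a leaf $R$, let $c_j(R)$ be
the number of bits that player $j$ writes on the way to $R$. A randomized protocol is a
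distribution over deterministic ones. It has advantage $\epsilon$ if it is correct with
probability at least $1/2+\epsilon$ on every input. Logarithms are to base $2$.

For Disjointness, each $Y_j$ is the family of subsets of $[n]$. We write
\[ \mathcal D=\{x: x_1\cap\cdots\cap x_k=\emptyset\}
\qquad\text{and}\qquad S_j=\bigcap_{l\ne j}x_l . \]
Player $j$ knows $S_j$, and $x\in\mathcal D$ if and only if $x_j\cap S_j=\emptyset$. A
protocol \emph{accepts} when it declares the sets disjoint.

\subsection{Grid Norms}

Fix a product distribution $\lambda=\lambda_1\times\cdots\times\lambda_k$ on $Y$ and
positive integers $L_1,\ldots,L_k$. Put $N=L_1\cdots L_k$. A \emph{random grid} consists of
independent samples $x_j^t\sim\lambda_j$, for $j\in[k]$ and $t\in[L_j]$. The samples
$x_j^1,\ldots,x_j^{L_j}$ form its $j$th \emph{side}. Each
$a\in[L_1]\times\cdots\times[L_k]$ picks out an input $x^a=(x_1^{a_1},\ldots,x_k^{a_k})$.
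For $W:Y\to[0,\infty)$ define
\[ Z(W)=\bE\prod_a W(x^a),\qquad \|W\|=Z(W)^{1/N}. \]
We use three immediate properties. We have $\|1\|=1$, we have $\|sW\|=s\|W\|$ for $s\ge0$,
and $W\le W'$ implies $\|W\|\le\|W'\|$. We never use a triangle inequality.

\section{The Grid Method}

Suppose that $Z(W)>0$. Let $P_W$ be the distribution on grids whose density with respect
to a random grid is $\prod_aW(x^a)/Z(W)$. Write $x^{\star}=(x_1^1,\ldots,x_k^1)$.

\begin{lemma}[Chessboard Estimate]\label{lem:chess}
Let $J\subseteq[k]$, and let $\phi:Y\to[0,\infty)$ depend only on the coordinates in $J$.
For $I\subseteq J$, let $B_I$ be the product of $\phi(x^a)$ over all $a$ such that $a_j=1$
for every $j\notin I$. Then
\[ \bE_{P_W}B_J\ \ge\ \big(\bE_{P_W}\phi(x^\star)\big)^{\prod_{j\in J}L_j}. \]
\end{lemma}

\begin{proof}
Fix $I\subseteq J$ and $r\in J\setminus I$, and condition on all sides of the grid except
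the $r$th. Every input $x^a$ contains exactly one sample from side $r$. Hence
\[ \prod_aW(x^a)=\prod_{t=1}^{L_r}w(x_r^t) \]
for a single function $w$ determined by the other sides. Under $P_W$, the samples on side
$r$ are therefore conditionally independent and identically distributed.

The product $B_I$ involves side $r$ only through $x_r^1$. Write it as $b(x_r^1)$, with $b$
determined by the other sides. Then $B_{I\cup\{r\}}=\prod_{t=1}^{L_r} b(x_r^t)$, so
\[ \bE_{P_W}\big[B_{I\cup\{r\}}\,\big|\,\text{other sides}\big]
 =\Big(\bE_{P_W}\big[B_I\,\big|\,\text{other sides}\big]\Big)^{L_r}. \]
Jensen's inequality gives $\bE_{P_W}B_{I\cup\{r\}}\ge(\bE_{P_W}B_I)^{L_r}$. Start from
$B_\emptyset=\phi(x^\star)$ and add the elements of $J$ one at a time.
\end{proof}

Taking the constant weight $1$ and $J=[k]$ shows that every $\phi\ge0$ satisfies
\begin{equation}\label{eq:mean}
\|\phi\|\ \ge\ \bE_\lambda\phi .
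\end{equation}
We now apply the estimate to a cylinder, with a general weight.

\begin{lemma}[Splitting Lemma]\label{lem:split}
Let $W:Y\to[0,\infty)$, and let $\phi$ be a cylinder in the $j$th dimension. Then
\[ \|W\|^{L_j}\ \le\ \|W\phi\|^{L_j}+\|W(1-\phi)\|^{L_j}. \]
\end{lemma}

\begin{proof}
We may assume $Z(W)>0$. Let $J=[k]\setminus\{j\}$ and $M=N/L_j$. Since $\phi$ is
$0/1$-valued and ignores coordinate $j$, we have $\prod_a\phi(x^a)=B_J^{L_j}=B_J$. By
Lemma~\ref{lem:chess},
\[ Z(W\phi)=Z(W)\,\bE_{P_W}B_J\ \ge\ Z(W)\big(\bE_{P_W}\phi(x^\star)\big)^{M}. \]
Taking $M$th roots gives
\[ \|W\phi\|^{L_j}\ \ge\ \|W\|^{L_j}\,\bE_{P_W}\phi(x^\star). \]
The same inequality holds for the cylinder $1-\phi$. Add the two.
\end{proof}

\begin{theorem}[Grid Method]\label{thm:grid}
For every deterministic protocol and every $W:Y\to[0,\infty)$ with $\bE_\lambda W>0$, there
is a non-empty leaf $R$ such that
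\[ \bE_\lambda W\ \le\ 2^{\sum_j c_j(R)/L_j}\,\|W\one_R\|. \]
\end{theorem}

\begin{proof}
At the root, $\|W\|\ge\bE_\lambda W$ by \eqref{eq:mean}. Suppose that we have reached a node
$V$ where player $j$ writes $\phi(x)$. The indicators of its children are $\one_V\phi$ and
$\one_V(1-\phi)$. By Lemma~\ref{lem:split}, applied to $W\one_V$, some child $V'$ satisfies
\[ \|W\one_{V'}\|\ \ge\ 2^{-1/L_j}\,\|W\one_V\|. \]
Move to that child and repeat. The leaf that we reach satisfies the stated inequality. It
is non-empty because $\|W\one_R\|>0$.
\end{proof}

Observe that $W$ is arbitrary. It need not be a product of cylinders, and it may depend on
the protocol.

\begin{remark}
The method has a natural limit. Let $\lambda$ be uniform on $(\{0,1\}^n)^k$ and let all
$L_j=L$. The grid in which every input equals a maximizer of $W$ shows that
$\|W\|\ge2^{-kn/L^{k-1}}\max W$. Once $L^{k-1}$ is much larger than $kn$, the grid norm is
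essentially the maximum, and some leaf retains that for free. For three players this happens
beyond $L\approx\sqrt n$.
\end{remark}

\section{The Grid Norm of Disjointness}

We allow the $k$ sets to have different densities. Put $\pi=1-2^{-1/n}$, and note that
$\pi\le1/n$. Call $\lambda$ \emph{balanced} if $x_j$ contains each element independently
with probability $p_j$, where $p_1\cdots p_k=\pi$. In that case $\lambda(\mathcal D)=1/2$.
The distribution $\mu$ is the case $p_1=\cdots=p_k=p$, and so $p\le n^{-1/k}$. Define
\[ \theta=\frac12\sum_{j=1}^k(L_j-1)\,p_j. \]

\begin{lemma}\label{lem:disj}
If $\lambda$ is balanced and $\theta\le1/2$, then $\|2\cdot\one_{\mathcal D}\|\le2^{\theta}$.
\end{lemma}

\begin{proof}
Some input of the grid is intersecting if and only if some element of $[n]$ occurs on all
$k$ sides. These events are independent for different elements. Hence
\[ Z(\one_{\mathcal D})=(1-\rho)^n,\qquad\text{where}\quad
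\rho=\prod_{j=1}^k\big(1-(1-p_j)^{L_j}\big). \]
By inclusion--exclusion,
\[ 1-(1-p_j)^{L_j}\ \ge\ L_jp_j\Big(1-\frac{(L_j-1)p_j}{2}\Big), \]
and the right side is non-negative because $\theta\le1/2$. Multiplying over $j$ gives
$\rho\ge m\pi$, where $m=N(1-\theta)$.

We have $m\ge1$, since either $N=1$ and $\theta=0$, or $N\ge2$ and $\theta\le1/2$.
Bernoulli's inequality now gives $1-\rho\le1-m\pi\le(1-\pi)^m$. Therefore
\[ Z(\one_{\mathcal D})\ \le\ (1-\pi)^{mn}=2^{-N(1-\theta)}, \]
that is, $\|\one_{\mathcal D}\|\le2^{\theta-1}$.
\end{proof}

No such bound holds for the complement of $\mathcal D$, because a single element common to
all the samples makes the whole grid intersecting. This is why we need weights, and cannot
simply count monochromatic grids.

\section{The Main Result}

\begin{theorem}[Main Theorem]\label{thm:main}
Let $\lambda$ be balanced, and let $L_1,\ldots,L_k$ be such that $\theta\le1/2$. Suppose that
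a deterministic protocol agrees with $\DISJ_k$ with probability at least $1/2+\epsilon$ under
$\lambda$, where $0<\epsilon\le1/2$. Then some non-empty leaf $R$ satisfies
\[ \sum_{j=1}^k\frac{c_j(R)}{L_j}\ \ge\ \epsilon-\theta. \]
\end{theorem}

\begin{proof}
Let $A$ be the set of accepted inputs, and put
\[ W=\one_{Y\setminus A}+2\cdot\one_{A\cap\mathcal D}. \]
Since $\lambda(\mathcal D\setminus A)+\lambda(A\cap\mathcal D)=1/2$, we have
\[ \bE_\lambda W=\tfrac12+\lambda\big(Y\setminus(A\cup\mathcal D)\big)+\lambda(A\cap\mathcal D)
=\tfrac12+\Pr_\lambda[\text{the protocol is correct}]\ \ge\ 1+\epsilon. \]
If $R$ is a rejecting leaf, then $W\one_R\le1$. If $R$ is an accepting leaf, then
$W\one_R\le2\cdot\one_{\mathcal D}$. By Lemma~\ref{lem:disj}, $\|W\one_R\|\le2^\theta$ in
both cases. Theorem~\ref{thm:grid} gives a non-empty leaf with
\[ \log(1+\epsilon)\ \le\ \theta+\sum_j c_j(R)/L_j. \]
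Finally, $\log(1+\epsilon)\ge\epsilon$ for $0\le\epsilon\le1$.
\end{proof}

\subsection{Disjointness on Independent Bits}

\begin{proof}[Proof of Theorem~\ref{thm:intro-main}]
For the lower bound, take every $L_j$ equal to $L=\lfloor\epsilon/(kp)\rfloor+1$. Then
$\theta=k(L-1)p/2\le\epsilon/2$. By Theorem~\ref{thm:main}, the cost is at least
\[ \frac{\epsilon L}{2}\ \ge\ \frac{\epsilon^2}{2kp}\ \ge\ \frac{\epsilon^2n^{1/k}}{2k}. \]

For the upper bound, let $\delta=(1/2-\epsilon)/3$. The sets $S_1$ and $S_2$ have expected
size $np^{k-1}\le n^{1/k}$. With probability at least $1-2\delta$, both have size at most
$s=n^{1/k}/\delta$. Players $1$ and $2$ announce whether this is so, and the protocol rejects
if it is not. Otherwise it remains to decide whether $S_1\cap S_2=x_1\cap\cdots\cap x_k$ is
empty.

H{\aa}stad and Wigderson \cite{HW07} showed that two players with public coins can decide
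disjointness of sets of size at most $s$ with $O(s)$ bits and any constant error. Run their
protocol with error $\delta$ and fix the coins by averaging.
\end{proof}

\begin{remark}
Player $1$ could instead run the distributed Grover search of \cite{BCW98} over the elements
of $S_1$, querying $x_1$ through player $2$. This uses
$O(\sqrt s\log n)=O(n^{1/(2k)}\log n)$ qubits. For constant $k$, no argument that is valid for
quantum protocols can therefore prove Theorem~\ref{thm:intro-main}.
\end{remark}

\subsection{Many Instances and Unequal Players}

\begin{corollary}\label{cor:product}
Let $T$ instances of $\DISJ_k$ be drawn independently from $\mu$. A protocol of cost at most
$Tn^{1/k}/(50k)$ answers all of them correctly with probability at most $2^{-T/10}$.
\end{corollary}

\begin{proof}
We may take the protocol to be deterministic. The $j$th forehead carries the $j$th set of
every instance, so the input distribution is again a product. Let $C$ be the set of inputs on
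which all answers are correct, and let $\sigma>0$ be its probability. Let $d(x)$ be the number
of disjoint instances in $x$, and put $W=2^{d}\one_C$. By Cauchy--Schwarz,
\[ \sigma^2\ \le\ \bE W\cdot\bE\,2^{-d}=(3/4)^T\,\bE W. \]

Take every $L_j$ equal to $L=\lfloor1/(5kp)\rfloor+1$. Then $\theta\le1/10$ and
$L\ge n^{1/k}/(5k)$. On a leaf $R$, the function $W\one_R$ is at most the product of
$2\cdot\one_{\mathcal D}$ over the instances that $R$ declares disjoint. The grids of
different instances are independent, so the norm of this product is the product of the norms.
Lemma~\ref{lem:disj} gives $\|W\one_R\|\le2^{T/10}$.

The cost is at most $LT/10$, so Theorem~\ref{thm:grid} gives $\bE W\le2^{T/5}$. Hence
$\sigma^2\le(2^{1/5}\cdot3/4)^T\le2^{-T/5}$.
\end{proof}

The freedom to give the grid sides of different lengths yields a worst-case trade-off.

\begin{corollary}\label{cor:tradeoff}
Suppose that a randomized protocol computes $\DISJ_k$ with advantage $\epsilon>0$, and that
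player $j$ never writes more than $c_j\ge1$ bits. Then
\[ c_1c_2\cdots c_k\ \ge\ n\,\Big(\frac{\epsilon^2}{3k^2}\Big)^k. \]
\end{corollary}

\begin{proof}
Let $L_j=\lceil2kc_j/\epsilon\rceil\le3kc_j/\epsilon$, so that $\sum_jc_j/L_j\le\epsilon/2$.
Put $\beta=(\pi N)^{1/k}$, and suppose that $\beta\le\epsilon/k$. Then the densities
$p_j=\beta/L_j$ define a balanced distribution with $\theta<k\beta/2\le\epsilon/2$. Some fixing
of the coins has advantage $\epsilon$ under this distribution, which contradicts
Theorem~\ref{thm:main}. Hence $N>(\epsilon/k)^k/\pi\ge n(\epsilon/k)^k$, and the claim follows
from the upper bound on the $L_j$.
\end{proof}

For example, if two of three players write at most $n^{0.1}$ bits each, then the third must
write $\Omega(n^{0.8})$ bits, in any number of rounds.

\subsection{Other Product Distributions}

The lower bound in Theorem~\ref{thm:intro-three} is the case $k=3$ of
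Theorem~\ref{thm:intro-main}. It remains to give a protocol for an arbitrary product
distribution. As in \cite{BFS86}, the players shrink the universe until a relevant set is small
enough to be listed. The new difficulty is that a message now depends on two of the sets, and
so correlates them. We deal with this by first cleaning two of the distributions separately.

Fix $t=n^{1/3}$ and $0<\delta<1$. Let $\nu$ be a distribution on subsets $X\subseteq[n]$. Call
an element $i$ \emph{heavy} for $\nu$ if $\Pr_\nu[i\in X]>2/t$. An event $E$ \emph{hides} $i$ if
$i$ is heavy and $\Pr_\nu[i\in X\mid E]\le1/t$. Call $\nu$ \emph{clean} if every event of
probability at least $\delta$ hides at most $n/t$ elements.

\begin{lemma}[Cleaning Lemma]\label{lem:clean}
For every $\nu$ there is a binary decision tree, whose questions are arbitrary predicates of
$X$, with the following properties. Its expected depth under $\nu$ is at most $2t/\delta$, and
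$\nu$ conditioned on any leaf is clean.
\end{lemma}

\begin{proof}
Consider the potential
\[ \psi(\nu)=\sum_{i=1}^n\min\Big\{1,\ \frac t2\Pr_\nu[i\in X]\Big\}\ \in\ [0,n]. \]
If the current conditional distribution is not clean, choose an event $E$ that witnesses this
and ask whether $X\in E$. Both answers have positive probability, because an event of
probability one hides nothing. The support shrinks at each step, so the tree is finite.

By concavity, no term of $\psi$ increases in expectation. The term of an element hidden by $E$
equals $1$ before the question. Afterwards it is at most $1/2$ on $E$ and at most $1$ off $E$.
Each question therefore lowers the expected potential by at least $(\delta/2)(n/t)$. The
expected number of questions is at most $2t/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-three}]
Let $\delta=(1/2-\epsilon)/5$. The protocol has three steps.

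\medskip\noindent\underline{Step 1.} Player $3$ announces the paths of $x_1$ and $x_2$ in the
trees that Lemma~\ref{lem:clean} gives for $\lambda_1$ and $\lambda_2$. If either path is longer
than $2t/\delta^2$, he rejects instead. By Markov's inequality this happens with probability at
most $2\delta$. From now on we condition on the two leaves. The input then has distribution
$\nu_1\times\nu_2\times\lambda_3$, where $\nu_1$ and $\nu_2$ are clean.

\medskip\noindent\underline{Step 2.} For $j=1,2$, player $j$ does the following. If
$\Pr_{\nu_j}[X\cap S_j=\emptyset]<\delta$, he rejects. Since $x_j$ is independent of $S_j$, this
causes an error with probability at most $\delta$. Otherwise he starts with $K_j=\emptyset$. As
long as some $i\in S_j$ has
\[ \Pr_{\nu_j}[\,i\in X\mid X\cap K_j=\emptyset\,]>1/t, \]
he adds the least such $i$ to $K_j$. Each addition multiplies the probability of the event
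$E_j=\{X: X\cap K_j=\emptyset\}$ by less than $1-1/t$. That probability stays at least $\delta$,
because $K_j\subseteq S_j$. Hence $|K_j|\le t\ln(1/\delta)$ at the end. He announces $K_j$, and
all players compute
\[ U_j=\big\{i\in[n]:\ \Pr_{\nu_j}[\,i\in X\mid E_j\,]\le1/t\big\}\ \supseteq\ S_j. \]

\medskip\noindent\underline{Step 3.} Player $3$ computes $V=x_1\cap x_2\cap U_1\cap U_2$. If
$|V|>6t/\delta$, he rejects. Otherwise he lists $V$, and player $1$ announces whether
$V\cap x_3$ is empty. This answer is correct, since $V\cap x_3=x_1\cap x_2\cap x_3$.

\medskip
We must bound the probability that a disjoint input is rejected because $V$ is large. Let $G$ be
the event that the input is disjoint and reaches Step 3. The elements that are heavy for neither
$\nu_1$ nor $\nu_2$ contribute at most $4n/t^2$ to the expected size of $x_1\cap x_2$.

Every other element of $V$ lies in $x_j\cap H_j$ for some $j\in\{1,2\}$, where $H_j$ is the set
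of elements of $U_j$ that are heavy for $\nu_j$. Condition on a value of $S_j$ for which player
$j$ does not reject. This fixes $E_j$ and $H_j$, and leaves $x_j$ distributed as $\nu_j$. The
elements of $H_j$ are hidden by $E_j$, so $|H_j|\le n/t$. On $G$ we have $x_j\in E_j$. Therefore
\[ \bE\big[\,|x_j\cap H_j|\,\one_G\ \big|\ S_j\big]
\ \le\ \sum_{i\in H_j}\Pr_{\nu_j}[\,i\in X\mid E_j\,]\ \le\ \frac n{t^2}. \]
Altogether $\bE[\,|V|\,\one_G]\le6n/t^2=6t$, so Step 3 errs with probability at most $\delta$.

The total error is at most $5\delta=1/2-\epsilon$. The cost is
$O(t/\delta^2+(t/\delta)\log n)=O(n^{1/3}\log n)$.
\end{proof}

For $k\ge4$, Theorem~\ref{thm:intro-main} is tight for $\mu$ when $k$ is constant. We do not know
whether some other product distribution is polynomially harder.

\end{document}
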